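\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\def\A{{\mathbb A}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HH{{\cal H}}
\def\OO{{\cal O}}
\def\GL{{\rm GL}}
\def\Sp{{\rm Sp}}
\def\Sym{{\rm Sym}}
\def\Ind{{\rm Ind}}
\def\bs{\backslash}

\newenvironment{pf}[1][Proof]{\noindent{\it #1.}}
{\hfill\rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{\bf Twisted Hecke eigenspaces in the cusps and non-escape of mass
on Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We show that for every $n$ the mass of a normalized cuspidal Hecke
eigenfunction on a congruence quotient of $\Sp_{2n}(\R)$ decays
polynomially in the cusps, uniformly in the eigenfunction. Hence there
is no escape of mass for Siegel--Maass forms of any degree. No bounds
towards the Ramanujan conjecture are used.
\end{abstract}

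\bigskip\bigskip

Rudnick and Sarnak \cite{RS} conjectured that the mass of Laplace
eigenfunctions on a negatively curved manifold becomes equidistributed
as the eigenvalue grows. For Hecke eigenfunctions on the modular surface
Lindenstrauss \cite{Li} proved that every limit is a multiple of the
area measure, and Soundararajan \cite{So} showed that no mass is lost in
the cusp. The latter result was extended to Hilbert modular varieties by
Zaman \cite{Z} and to a hyperbolic $4$-manifold by de Faveri and
Shem-Tov \cite{FS}. These spaces have $\Q$-rank one, and the proofs rest
on explicit recursions for Fourier coefficients. In higher rank
Silberman and Venkatesh \cite{SV1,SV2} constructed microlocal lifts and
proved entropy bounds, but left escape of mass open
\cite[\S6.3]{SV2}. For Siegel modular forms, equidistribution of mass is
known for Saito--Kurokawa lifts under the generalized Riemann hypothesis
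\cite{JLS}. In this note we rule out escape of mass for $\Sp_{2n}$, for
all $n$.

The method comes from Neshveyev's proof \cite{N} of the Bost--Connes
phase transition theorem. There the projection onto a joint eigenspace
of the operators $f\mapsto f(m\,\cdot)$, possibly twisted by $m^{it}$,
is built up one prime at a time, and it is controlled by a divergent
Euler product. We do the same in a cusp. If mass escaped, a weighted
piece of the eigenfunction would be close to several differently twisted
joint eigenspaces at once. Each prime separates these spaces by a
definite angle, and the Euler product of the cosines is too small to
allow this. The main difficulty is to bound the angle, since normalized
Hecke operators in a cusp can have norm a large power of $p$.

\bigskip

Fix $n\ge1$. Let $G=\Sp_{2n}$, and give $X=G(\Q)\bs G(\A)$ its invariant
probability measure. A point $g\in X$ defines a lattice
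$\Lambda_g=g_\infty^{-1}(\Q^{2n}\cap g_f\hat\Z^{2n})\subset\R^{2n}$,
self-dual for the symplectic form. Let $\ell(g)$ be the length of its
shortest nonzero vector. The sets $\{\ell\ge\varepsilon\}$ are compact.

For self-dual lattices $L,L'\subset\Q_p^{2n}$ put
$d(L,L')=\log_p[L:L\cap L']$. Identify $G(\Q_p)/G(\Z_p)$ with the set of
such lattices, and let $T_{p,j}$ be the Hecke operator given by $p^{-nj}$
times the sum over all lattices at distance $j$. Fix a finite set $S$ of
primes containing $2$. A {\it Hecke eigenfunction} is a function on $X$
that, for every $p\notin S$, is $G(\Z_p)$-invariant and an eigenfunction
of all the $T_{p,j}$.

\medskip\noindent
{\sc Theorem.} {\it There is a constant $C(n,S)$ such that every bounded
Hecke eigenfunction $\varphi$ with $\|\varphi\|_2=1$ satisfies}
$$
\int_{\{\ell<\varepsilon\}}|\varphi|^2\le
C(n,S)\,\varepsilon^{1/(160n^2)}\quad\hbox{\it for all }\varepsilon>0.
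$$

Boundedness is only a qualitative assumption, and it holds for cusp
forms. Below, $C$, $c$ and implied constants depend only on $n$.

\bigskip

We first work at one odd prime $p$, which we drop from the notation.
Write $F=\Q_p$, $\OO=\Z_p$. By B\"ocherer's theorem \cite{B} the series
$Z(t)=\sum_{j\ge0}T_jt^j$ satisfies
$$
Z(t)Q(t)=N(t),\quad\hbox{where}\quad
N(t)=(1-p^{-n}t)\prod_{j=1}^n(1-p^{2j-2n}t^2)
\eqno(1)
$$
and $Q(t)=1+Q_1t+\dots+Q_{2n+1}t^{2n+1}$ has coefficients in the Hecke
algebra. By (1), $Q_j$ is a real polynomial in $T_1,\dots,T_j$. It is
self-adjoint, it involves only lattices at distance at most $j$, and the
absolute values of its coefficients add up to at most $p^C$.

Let $1\le k\le n$ and $m=n-k$. Write $F^{2n}=F^k\oplus E\oplus F^k$,
where $E=F^{2m}$ is symplectic with standard lattice $L$. The stabilizer
of the first summand is $P=(\GL_k\times G')\ltimes U$, where
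$G'=\Sp(E)$. The elements of $U$ are the maps
$$
[x,b]\colon(s,v,s')\mapsto
\big(s+x^*v+(\tfrac12x^*x+b)s',\ v+xs',\ s'\big),
$$
where $x=(x_1,\dots,x_k)\in E^k$, $b\in\Sym_k(F)$ and
$(x^*v)_i=\langle x_i,v\rangle$. For $g\in P$ with component $a\in\GL_k$
put $\nu(g)=\log_p|\det a|$ and $\Delta(g)=|\det a|^{2n-k+1}$. Let
$K=\GL_k(\OO)$ and $K'=G'(\OO)$, and denote by $Z'$, $Q'$, $N'$ the
objects in (1) for $G'$.

Let $\rho$ be any unitary representation of $P$ on a separable Hilbert
space. Denote by $\HH$ the space of $P(\OO)$-fixed vectors and by $e$
the projection onto the $U(\OO)$-fixed vectors. For $z\ne0$ the Hecke
algebra of $G$ acts on $\HH$ as on the spherical vectors of the
representation induced from $z^\nu\rho$. Thus, with $\Lambda=\OO^{2n}$,
the operator $T_j$ acts by
$$
p^{-nj}\sum_{g\in P/P(\OO),\ d(\Lambda,g\Lambda)=j}
z^{\nu(g)}\Delta(g)^{1/2}\rho(g).
$$
We write $Z_z$, $Q_z$, $Q_{j,z}$ for the images of $Z$, $Q$, $Q_j$.

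On the $K$-fixed vectors consider the commuting normal operators
$$
A_j=p^{-j(k-j)/2}\sum_a\rho(a),\qquad 0\le j\le k,
$$
the sum being over the cosets $aK$ with
$\OO^k\subset a\OO^k\subset p^{-1}\OO^k$ and $\nu(a)=j$. They preserve
$\HH$, and $V=A_k$ is an isometry of $\HH$. Put
$$
A(t)=\sum_j(-t)^jA_j,\qquad A^*(t)=\sum_j(-t)^jeA_j^*.
$$
On the joint spectrum of the $A_j$ we have
$A(t)=\prod_{j=1}^k(1-\alpha_jt)$, where the $\alpha_j$ are the Satake
parameters.

Finally, fix a character $\psi$ of $F$ with conductor $\OO$. Characters
of the center of $U$ have the form $[0,b]\mapsto\psi({\rm tr}\,bT)$ with
$T\in\Sym_k(F)$. Let $\gamma(t)$ be the operator given, for integral
$T$, by
$$
\gamma(t)=(1-p^{-n}t)(1+\chi p^{\mu-n}t)
\prod_{1\le j<\mu}(1-p^{2j-2n}t^2),\qquad
\mu=k-\tfrac12{\rm rank}(T\bmod p).
$$
Here $\chi=0$ if the rank is odd, and otherwise $\chi=1$ or $-1$
according as the nondegenerate part of $T\bmod p$ is split or not. Then
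$\gamma(p^{n-l})$ is the density of primitive representations of $T$ by
the split quadratic form in $2l$ variables, see \cite[Ch.~1, 5]{K}. The
operator $\gamma(t)$ preserves $\HH$. For $|t|<1$ it is invertible there
and equals $1+O(|t|)$.

For $k=n$ the next identity is a form of Andrianov's factorization of
Hecke polynomials \cite{A}. Its proof uses the Weil representation, in
the spirit of the doubling method \cite{PSR}.

\medskip\noindent
{\sc Lemma 1.} {\it As power series with coefficients in $B(\HH)$,}
$$
Z_z(t)=A(zt)^{-1}\,\gamma(t)\,eZ'(t)\,A^*(t/z)^{-1}.
$$

\begin{pf}
All coefficients are Laurent polynomials in $z$, and $z^\nu\rho$ is
unitary for $|z|=1$, so we may take $z=1$. It suffices to treat
$t=p^{n-l}$ for large integers $l$, when everything below converges
absolutely. Let $\omega$ be the natural representation of $P$ on
$L^2((F^{2n})^l)$, and let $\Phi$ be the characteristic function of
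$\Lambda^l$. Then $(\omega(g)\Phi,\Phi)=p^{-l\,d(\Lambda,g\Lambda)}$, so
$$
Z_1(t)=\int_P(\omega(g)\Phi,\Phi)\,\Delta(g)^{1/2}\rho(g)\,dg,
\eqno(2)
$$
where $dg$ is the left Haar measure giving $P(\OO)$ mass one.

Apply the Fourier transform in $s$, with dual variable $\sigma$. The
space becomes $L^2(F^{k\times2l};L^2(E^l))$, with variable
$\xi=(\sigma,s')$, and $\Phi$ becomes
$1_{\OO^{k\times2l}}\otimes1_{L^l}$. For $a\in\GL_k$ we have
$(\omega(a)\Psi)(\xi)=|\det a|^l\Psi(a^\top\xi)$. On the fiber over
$\xi$, the element $[x,b]$ acts, up to a scalar, as translation by $xs'$
followed by multiplication by $\psi(-\langle x\sigma,\cdot\rangle)$. The
element $[0,b]$ acts by the scalar $\psi(-{\rm tr}\,b\,T(\xi))$, where
$T(\xi)=\frac12(s'\sigma^\top+\sigma s'^\top)$.

Call $\xi$ primitive if its columns generate $\OO^k$. Let $\Phi_0$ be
the restriction of $\Phi$ to the primitive $\xi$. This vector is
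$P(\OO)$-fixed, and $\Phi=\sum_a|\det a|^{-l}\omega(a)\Phi_0$, the sum
being over the cosets $aK$ with $a\OO^k\supset\OO^k$. Insert this twice
into (2) and change variables. We get $Z_1(t)={\cal A}I{\cal A}^*$ on
$\HH$, where $I$ is the integral (2) with $\Phi_0$ in place of $\Phi$,
and
$$
{\cal A}=\sum_a|\det a|^{-l}\Delta(a)^{1/2}\rho(a)
=\sum_a\big(p^{-(k-1)/2}t\big)^{\nu(a)}\rho(a)=A(t)^{-1}.
$$
The last equality is Tamagawa's identity \cite{T}.

The integrand of $I$ vanishes outside $UG'K$. Fix $g'\in G'$ and put
$d'=d(L,g'L)$. The function
$[x,b]\mapsto(\omega([x,b]g')\Phi_0,\Phi_0)$ is left invariant under
$U(\OO)$ and right invariant under $g'U(\OO)g'^{-1}$. The fiber over
$\xi$ contributes to it only if all columns of $xs'$ and $x\sigma$ lie
in $L+g'L$. Since $\xi$ is primitive, this forces $x\in(L+g'L)^k$, a set
of measure $p^{kd'}$. Every such $[x,b]$ is brought to the center by the
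two invariances. At $[0,b]$ the function equals
$$
p^{-ld'}\int_{\xi\ {\rm primitive}}\psi(-{\rm tr}\,b\,T(\xi))\,d\xi .
$$
By Fourier inversion, its integral against $\rho([0,b])\,db$ is
$p^{-ld'}\gamma(t)$. Hence
$$
I=\sum_{g'\in G'/K'}p^{(k-l)d'}\gamma(t)e\rho(g')=\gamma(t)eZ'(t),
$$
because $p^{k-l}=p^{-m}t$.
\end{pf}

The coefficients of $Z'$ can be very large. The next lemma shows that
the projection $e$ in Lemma~1 nevertheless loses almost nothing.

\medskip\noindent
{\sc Lemma 2.} {\it Let $y\in\HH[[t]]$ and $w=Z'(t)y$, and suppose that
$ew$ converges for $|t|<1$. Then $w$ and $y$ converge for
$|t|\le t_0=1/(8n)$, and for such $t$}
$$
\|w(t)\|\le2\|ew(t)\|,\qquad Q'(t)w(t)=N'(t)y(t).
$$

\begin{pf}
We may assume $m\ge1$. We work with vectors fixed by $[0,b]$ for all
integral $b$. Fix $i\le k$, and for $v\in E$ write $\rho(v)$ for
$\rho([x,0])$, where $x$ has $v$ in the $i$th place and zeros elsewhere.
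This gives a representation of every self-dual lattice $L'\subset E$.
The characters of $L'$ are parametrized by $E/L'$. Let $e_{L'}$ be the
projection onto the $L'$-fixed vectors, and put $e_i=e_L$. The $e_i$
commute with each other and with $K'$, and $e=e_1\cdots e_k$.

For $M\subset L'$ of index $p$, let $J_{M,L'}$ be the projection onto
the sum of the eigenspaces of those $\eta\in E/L'$ that generate a group
containing $M^\vee/L'$. As $M$ varies, these projections are mutually
orthogonal and add up to $1-e_{L'}$. Their number is
$(p^{2m}-1)/(p-1)$, which lies between $p$ and $\frac32p^{2m-1}$. For a
$K'$-fixed vector $w$ put $w_{g'L}=\rho(g')w$, and define
$$
\Gamma_iw=p^{-m}\sum_MJ_{M,L}\sum_{L_1}w_{L_1}.
$$
Here $M\subset L$ has index $p$, and $L_1$ runs over the $p$ self-dual
lattices other than $L$ that contain $M$.

We claim that $\|\Gamma_i\|\le3$. The stabilizer of $L_1$ fixes
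$w_{L_1}$ and permutes the projections $J_{M,L_1}$ transitively. So
$\|J_{M,L_1}w_{L_1}\|\le p^{-1/2}\|w\|$. Next we show that
$$
\Big\|J_{M,L}\sum_{L_1}(1-J_{M,L_1})\,J_{M,L}\Big\|\le2.
\eqno(3)
$$
All these projections preserve the eigenspaces of $M$. Consider first a
character $\eta\in E/M^\vee$ of $M$ of order $p^j>1$. On its eigenspace
$J_{M,L_1}$ equals $0$ or $1$ according as $p^j\eta\in M^\vee/M$ lies in
$L_1/M$ or not, and the same holds for $L$. If $J_{M,L}=1$ there, then
$p^j\eta$ is nonzero and lies in exactly one $L_1/M$, so the sum in (3)
equals $1$. On the $M$-fixed vectors we have $1-J_{M,L_1}=e_{L_1}$, and
$$
e_L+\sum_{L_1}e_{L_1}=1+p^{-1}\sum_{v\in M^\vee/M}\rho(v).
$$
The operators $\rho(v)$ generate a representation of the Heisenberg
group of order $p^3$. Where its center acts nontrivially, the last term
is the parity operator, of norm one. Where the center acts trivially,
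the last term has range in the $L$-fixed vectors, which $J_{M,L}$ kills.
This proves (3). It follows that
$\|J_{M,L}\sum_{L_1}w_{L_1}\|\le(1+\sqrt2)p^{1/2}\|w\|$, and summing the
squares over $M$ proves the claim.

Now let $w=Z'(t)y$ and $\tau=p^{-m}t$, so that
$w_{L_1}=\sum_{L'}\tau^{d(L_1,L')}y_{L'}$. Fix $M\subset L$. For each
$L'$ the lattice $L^*=M+(L'\cap M^\vee)$ is self-dual. Its distance from
$L'$ is one less than that of each of the other $p$ self-dual lattices
containing $M$. Since $y_{L'}$ is fixed by $L\cap L'$, we have
$J_{M,L}y_{L'}=0$ unless $M^\vee\subset L+L'$, and in that case
$L^*\ne L$. Comparing the coefficients of each $y_{L'}$ we obtain
$$
(1+(p-1)\tau)\,J_{M,L}w=\tau J_{M,L}\sum_{L_1}w_{L_1}.
$$
Summing over $M$ gives $(1+(p-1)\tau)(1-e_i)w=t\Gamma_iw$. Therefore
$$
w=ew+\Gamma(t)w,\quad\hbox{where}\quad
\Gamma(t)=\frac t{1+(p-1)\tau}\sum_{i=1}^ke_1\cdots e_{i-1}\Gamma_i.
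$$
As $\Gamma(0)=0$ and $\|\Gamma(t)\|<1/2$ for $|t|\le t_0$, the
assertions about $w$ follow. Those about $y$ follow from (1) for $G'$.
\end{pf}

The operators $A_j$ can also be large, but their large part is
essentially central.

\medskip\noindent
{\sc Lemma 3.} {\it There is $R\ge8n$, depending only on $n$, such that
the coefficients of $A^>(t)=\prod_{|\alpha_j|>R}(1-\alpha_jt)$ commute
with $e$ and $\gamma(t)$.}

\medskip
\begin{pf}
Put $A^\circ(t)=\prod_{|\alpha_j|\ne1}(1-\alpha_jt)$. Consider first an
irreducible unitary representation of $\GL_k\ltimes F^k$. By repeated
use of Mackey's theorem (cf.\ \cite{BZ}), its restriction to $\GL_k$ is
parabolically induced from
$\pi\otimes\Ind_{N_{k-j}}^{\GL_{k-j}}\psi$. Here $0\le j\le k$, $\pi$ is
an irreducible unitary representation of $\GL_j$, and $N_{k-j}$ is the
upper unitriangular group. The second factor is tempered because
$N_{k-j}$ is amenable. Thus $A^\circ$ is determined by $\pi$ and is
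scalar. By direct integral decomposition we conclude:

\smallskip\noindent
$(*)$ in any unitary representation of $\GL_k\ltimes F^k$, the
polynomial $A^\circ$ commutes with the projection onto the $\OO^k$-fixed
vectors.

\smallskip\noindent
The same holds for the dual action on $F^k$. For $v$ in a basis of $L$,
statement $(*)$ applies to the abelian group
$\{[x,0]:x\in(Fv)^k\}$. The integral points of these groups and of the
center generate $U(\OO)$. So it remains to show that $A^>$ commutes with
all bounded $K$-invariant functions of $T$.

We may assume that we have an irreducible representation of
$\GL_k\ltimes\Sym_k(F)$. It lives on the orbit of a form of some rank
$j$, with nondegenerate part $T_0$. Its restriction to $\GL_k$ is
$\Ind_{P_1}^{\GL_k}\rho_1$. Here $P_1=(\GL_j\times\GL_{k-j})\ltimes U_1$
is the stabilizer of the radical, and $\rho_1$ is induced from
$({\rm O}(T_0)\times\GL_{k-j})\ltimes U_1$. The $K$-fixed vectors are
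identified with the $P_1(\OO)$-fixed vectors of $\rho_1$, on which
$$
A(t)=e'A_{(j)}(t)A_{(k-j)}(t).
\eqno(4)
$$
Here $e'$ is the projection onto the $U_1(\OO)$-fixed vectors, and the
other two factors are the polynomials $A(t)$ of the two blocks. Indeed,
every $P_1(\OO)$-orbit of lattices in the definition of $A(t)$ contains
a coordinate lattice. So each orbit contributes a multiple of one term
of (4). The multiples do not depend on $\rho_1$, and they are the
asserted ones when $U_1$ acts trivially.

The coefficients of $A_{(j)}$ have norm at most $2^j$. To see this, let
$\Xi$ be the Harish-Chandra function of $\GL_j$. It is integrable over
${\rm O}(T_0)$ (cf.\ \cite{GO}). Indeed, the Cartan double coset of
${\rm O}(T_0)$ with parameters $\mu_1\ge\mu_2\ge\dots\ge0$ has volume
comparable to $p^{\sum(j-2i)\mu_i}$, while $\Xi$ is bounded on it by a
polynomial in the $\mu_i$ times $p^{-\sum(j+1-2i)\mu_i}$. The function
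$g\mapsto\int_{{\rm O}(T_0)}\Xi(hg)\,dh$ is then a positive Hecke
eigenfunction on ${\rm O}(T_0)\bs\GL_j$ with eigenvalues $\binom ji$.
Schur's test gives the bound.

By $(*)$, applied to each of the $j$ copies of $F^{k-j}$ in $U_1$, the
polynomial $A^\circ_{(k-j)}$ commutes with $e'$. So (4) gives
$A=A^\circ_{(k-j)}B$, where the coefficients of $B$ have norm at most
$2^k$. They lie in the commutative C$^*$-algebra generated by the
coefficients of $A$ and $A^\circ_{(k-j)}$. The inverse roots of $B$ are
therefore bounded in terms of $n$, and $A^>=A^>_{(k-j)}$ for a suitable
$R$. Finally, $K$-invariant functions of $T$ act on $\rho_1$ as
functions on ${\rm O}(T_0)\bs\GL_j$, so they commute with $\GL_{k-j}$.
\end{pf}

We can now estimate the angle between twisted eigenspaces. The estimate
is uniform in $p$, in $\rho$ and in the eigenvalues.

\medskip\noindent
{\sc Lemma 4.} {\it Let $\theta>0$ be small enough in terms of $n$. Let
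$z_0,\dots,z_{4n}$ have a common modulus in $[\theta,1]$ and mutual
distances at least $\theta$. Let $q_1,\dots,q_{2n+1}$ be complex
numbers, and let $\Pi_r$ be the spectral projection of
$\sum_j(Q_{j,z_r}-q_j)^*(Q_{j,z_r}-q_j)$ for the interval
$[0,\theta^{18n}]$. Then}
$$
\|\Pi_{4n}\cdots\Pi_1\Pi_0\|^2\le1-\theta^{19n}.
$$

\begin{pf}
Put $\eta=\theta^{9n}$. It suffices to show that no unit vector $u$
satisfies $\|u-\Pi_ru\|\le\eta$ for all $r$. Indeed, given a unit vector
$v_0$, put $v_{r+1}=\Pi_rv_r$. Then for some $r$
$$
\eta<\|v_0-\Pi_rv_0\|\le\|v_0-v_{r+1}\|\le\sum_{j=0}^{4n}\|v_j-v_{j+1}\|
\le\big((4n+1)(1-\|v_{4n+1}\|^2)\big)^{1/2}.
$$
By Lemmas 1 and 3, the spectral subspaces $\{A^>\ne1\}$ and $\{A^>=1\}$
of $\HH$ reduce all the $\Pi_r$. We may therefore treat them separately.

Suppose such a $u$ exists in one of them. Put $u_r=\Pi_ru$ and
$q(t)=1+\sum_jq_jt^j$. Then $Q_{z_r}(t)u_r=q(t)u_r+f_r(t)$, where the
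coefficients of the polynomial $f_r$ have norm at most $\eta$. Define
power series $y_r$ and $w_r$ by
$$
A^*(t/z_r)y_r(t)=q(t)u_r+f_r(t),\qquad w_r=Z'(t)y_r.
\eqno(5)
$$
By (1) and Lemma 1,
$$
ew_r(t)=N(t)\gamma(t)^{-1}A(z_rt)u_r.
\eqno(6)
$$
Hence Lemma 2 applies to $y_r$.

Assume first that $A^>\ne1$. Choose an inverse root $\alpha$ of $A^>$ as
a Borel function of its coefficients, and let $\zeta=1/\bar\alpha$. This
is a normal operator of norm at most $t_0$, and it commutes with $e$ and
the $A_j^*$. Since $y_r$ converges for $|t|\le t_0$, we may substitute
$z_r\zeta$ for $t$ in the first equation of (5), writing its powers on
the left. The left side vanishes, so $\|q(z_r\zeta)u_r\|=O(\eta)$. Put
$q_0=1$ and
$$
D(z)=\Big(\sum_j|q_j\zeta^j|^2\Big)^{-1/2}q(z\zeta)
=\sum_{j=0}^{2n+1}d_jz^j .
$$
Then $\sum_jd_j^*d_j=1$. The normalizing factor is a contraction, so
$\|D(z_r)u\|=O(\eta)$ for all $r$. Lagrange interpolation gives
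$\|d_ju\|=O(\theta^{-2n-1}\eta)$ for all $j$, which is impossible for
small $\theta$.

Assume now that $A^>=1$, so that $\|A_j\|\le C$. Since $q(0)=1$, we can
fix $t\in[\theta^4/2,\theta^4]$ with $|q(t)|\ge c$. As
$|t/z_r|\le\theta^3$, equation (5) gives
$$
y_r(t)/q(t)=A^*(t/z_r)^{-1}u+O(\eta).
$$
In particular $\tilde y=y_0(t)/q(t)=u+O(\theta^3)$. By (6) and Lemma 2
we have $\|w_0(t)\|\le C$. The operator $Q'(t)$ is self-adjoint and
commutes with $V$, and $Q'(t)w_r(t)=N'(t)y_r(t)$ with $N'(t)$ real and
nonzero. Therefore
$$
(w_r(t),Vy_0(t))=(y_r(t),Vw_0(t)).
$$
Since $Vy_0(t)\in\HH$, we may replace $w_r$ by $ew_r$ on the left.
Dividing by $\overline{q(t)}$, we find that the function
$$
\phi(z)=N(t)\big(\gamma(t)^{-1}A(zt)u,V\tilde y\big)
-\frac{q(t)}{\overline{q(t)}}\big(A^*(t/z)^{-1}u,Vw_0(t)\big)
$$
satisfies $\phi(z_r)=O(\eta)$ for all $r$.

The function $\phi$ is a Laurent series $\sum_{j\le k}\phi_jz^j$ with
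$|\phi_{-j}|\le C(Ct)^j$ for $j\ge1$. Its top coefficient is
$$
\phi_k=N(t)(-t)^k\big(\gamma(t)^{-1}Vu,V\tilde y\big).
$$
Since $V$ is an isometry, $|\phi_k|\ge c\theta^{4k}$. On the other hand,
the polynomial $\sum_{j=-3k}^k\phi_jz^{j+3k}$ has degree $4k$, and its
values at $z_0,\dots,z_{4k}$ are $O(\eta+\theta^{9k+3})=O(\theta^{9k})$.
Interpolation gives $\phi_k=O(\theta^{5k})$, a contradiction.
\end{pf}

\bigskip

We return to the global setting. For a rational subspace
$W\subset\Q^{2n}$ let $D(g,W)$ be minus the logarithm of the covolume of
$\Lambda_g\cap g_\infty^{-1}W_\R$ in its span. It is zero for $W=0$ and
$W=\Q^{2n}$. For $0<\dim W=k<2n$ put $c_k=k(2n-k)$ and
$$
h(g,W)=D(g,W)/c_k,\qquad H(g)=\max\{0,\ \max_Wh(g,W)\}.
$$
Then $H$ is a function on $X$. Such heights are standard, see
\cite{G,EMM}. Since $\Lambda_g$ is self-dual, $D(g,W^\perp)=D(g,W)$. We
also have
$$
D(g,W)+D(g,W')\le D(g,W\cap W')+D(g,W+W').
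\eqno(7)
$$
If $H(g)>0$, the maximum is attained at an isotropic subspace. Indeed,
take a maximizing $W$ of dimension $k\le n$. Then (7) with $W'=W^\perp$
forces $W\cap W^\perp=W$. Moreover, since $c_{k-j}+c_{k+j}=c_k+c_k-2j^2$,
inequality (7) shows that for $W\ne W'$ of the same dimension
$$
h(g,W)\ge y>0,\ \ h(g,W')\ge y\quad\Longrightarrow\quad
H(g)\ge(1+n^{-2})y.
\eqno(8)
$$

Fix $k\le n$. Let $W_k$ be the standard isotropic subspace of dimension
$k$, and let $P$ now denote its stabilizer over $\Q$. Put
$X_k=P(\Q)\bs G(\A)$. This space covers $X$ and carries the function
$h(g)=h(g,W_k)$. Let $\HH_k$ be the space of functions in $L^2(X_k)$
that are $G(\Z_p)$-invariant for all $p\notin S$.

Denote by $G_S$ the product of $G(\R)$ and the $G(\Q_p)$, $p\in S$, and
by $\A^S$ the finite adeles away from $S$. By the Iwasawa decomposition,
$\HH_k$ is the space of $\prod_{p\notin S}P(\Z_p)$-fixed vectors in
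$L^2(P(\Q)\bs(G_S\times P(\A^S)))$, taken with left Haar measure. On
this space the groups $P(\Q_p)$, $p\notin S$, act by commuting unitary
representations $\rho(g)f=\Delta(g)^{-1/2}f(\,\cdot\,g)$. The Hecke
operators at $p$ act on $\HH_k$ as in the local setting with $z=1$.
Right translation by $g\in P(\Q_p)$ adds $\nu(g)c_k^{-1}\log p$ to $h$.
Hence for complex $s$
$$
e^{sh}Q_{p,j}\,e^{-sh}=Q_{p,j,z},\quad\hbox{where}\quad z=p^{-s/c_k}.
\eqno(9)
$$
Put $\delta=1/(80n)$.

\medskip\noindent
{\sc Proposition.} {\it Let $Y$ be large enough in terms of $n$ and $S$,
and let $0\le\beta\le\delta$. Suppose that $u\in\HH_k$ vanishes outside
$\{|h-Y|\le Y\}$, and that there are numbers $q_{p,j}$ with
$$
\|(e^{\beta h}Q_{p,j}\,e^{-\beta h}-q_{p,j})u\|\le Y^{-120n}\|u\|
$$
for all primes $p\notin S$, $p\le Y^{80n}$, and all $1\le j\le2n+1$.
Then $u=0$.}

\medskip
\begin{pf}
Assume $\|u\|=1$. For $0\le r\le4n$ put
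$$
u_r=e^{irY^{-2}(h-Y)}u,\qquad z_{p,r}=p^{-(\beta+irY^{-2})/c_k}.
$$
Then $\|u_r-u\|=O(Y^{-1})$. For each of our primes the points $z_{p,r}$
have a common modulus in $[Y^{-1},1]$, and their mutual distances are at
least $\theta=Y^{-4}$. Let $\Pi_{p,r}$ be the corresponding projections
from Lemma~4. Projections belonging to different primes commute. So
$\Pi_r=\prod_p\Pi_{p,r}$ is a projection.

By (9) we have $\|(Q_{p,j,z_{p,r}}-q_{p,j})u_r\|\le Y^{-120n}$, whence
$$
\|u_r-\Pi_{p,r}u_r\|=O(\theta^{-9n}Y^{-120n})=O(Y^{-84n}).
$$
Summing over $p$ gives $\|u-\Pi_ru\|=O(Y^{-1})$, and therefore
$\|\Pi_{4n}\cdots\Pi_0u\|\ge1/2$. But we have at least $Y^{77n}$ primes,
so Lemma~4 yields
$$
\|\Pi_{4n}\cdots\Pi_0\|^2\le\prod_p\|\Pi_{p,4n}\cdots\Pi_{p,0}\|^2
\le(1-Y^{-76n})^{Y^{77n}}.
$$
The right side tends to zero as $Y\to\infty$.
\end{pf}

\begin{pf}[Proof of the Theorem]
For $y\ge0$ put $M(y)=\int_{\{H\ge y\}}|\varphi|^2$. By Minkowski's
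theorem, $H\ge y>0$ implies $\ell\le Ce^{-y}$. By Siegel's mean value
formula this set has measure $O(e^{-2ny})$. As $\varphi$ is bounded, the
function $M(y)e^{2\delta y-\sqrt y}$ is bounded. Choose $Y$ at which it
is at least half of its supremum, so that in particular $M(Y)>0$.

It suffices to bound $Y$ in terms of $n$ and $S$. For then
$M(y)\le C(n,S)e^{-\delta y}$ for all $y$, while $\ell<\varepsilon$
implies $H\ge(2n)^{-1}\log(1/\varepsilon)$.

So suppose that $Y$ is large, and put
$\beta=\delta-1/(4\sqrt Y)\in[0,\delta]$. The choice of $Y$ gives
$$
M(y)e^{2\beta(y-Y)}\le2M(Y)
\exp\Big(-\frac{(\sqrt y-\sqrt Y)^2}{2\sqrt Y}\Big)
\quad\hbox{for all }y\ge0.
\eqno(10)
$$
Let $\kappa=1/(4n^2)$. By (10) the set $\{Y\le H\le(1+\kappa)Y\}$ has
mass at least $M(Y)/2$. Hence there is $k\le n$ such that, on a part of
this set of mass at least $M(Y)/(2n)$, the value $H$ is attained at an
isotropic subspace of dimension $k$. For real $\lambda$ put
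$$
\Omega_\lambda=\{g\in X_k:\ h(g)\ge(1-\kappa)Y-\lambda,\ \
H(g)\le(1+\kappa)Y+\lambda\}.
$$
By (8), $\Omega_\lambda$ maps injectively to $X$ when
$\lambda=O(\log Y)$. Define
$$
u=e^{\beta(h-Y)}1_{\Omega_0}\varphi\in\HH_k.
$$
It vanishes outside $\{|h-Y|\le\kappa Y\}$. Since $G(\Q)$ is transitive
on isotropic subspaces of dimension $k$, we have
$\|u\|^2\ge M(Y)/(2n)$.

Let $p\notin S$, $p\le Y^{80n}$, and let $q_{p,j}$ be the eigenvalue of
$Q_{p,j}$ on $\varphi$. Then
$$
(e^{\beta h}Q_{p,j}\,e^{-\beta h}-q_{p,j})u
=e^{\beta(h-Y)}\big(Q_{p,j}(1_{\Omega_0}\varphi)
-1_{\Omega_0}Q_{p,j}\varphi\big).
\eqno(11)
$$
Between two points related by $Q_{p,j}$, the functions $h$ and $H$
change by at most $\lambda=(2n+1)\log p$. Only pairs with exactly one
point in $\Omega_0$ contribute to (11). Both points of such a pair lie
in $\Omega_\lambda\setminus\Omega_{-\lambda}$. So the squared norm of
(11) is at most
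$$
p^C\int_{\Omega_\lambda\setminus\Omega_{-\lambda}}
e^{2\beta(h-Y)}|\varphi|^2 .
$$
Put $y_\pm=(1\pm\kappa)Y-\lambda$. At every point of the domain of
integration, one of the two choices of sign gives both $H\ge y_\pm$ and
$h\le y_\pm+2\lambda$. By injectivity and (10), the last expression is
at most
$$
p^Ce^{4\beta\lambda}\sum_\pm M(y_\pm)e^{2\beta(y_\pm-Y)}
\le Y^Ce^{-c\sqrt Y}\|u\|^2 .
$$
For large $Y$ the Proposition now gives $u=0$, a contradiction.
\end{pf}

\noindent
{\sc Corollary.} {\it Let $\Gamma\subset\Sp_{2n}(\Z)$ be a congruence
subgroup. Let $\varphi_1,\varphi_2,\dots$ be $L^2$-normalized cusp forms
on $\Gamma\bs\Sp_{2n}(\R)$ that are eigenfunctions of the Hecke
operators at all primes not dividing the level. Then every weak-$*$
limit of the measures $|\varphi_j|^2dg$ is a probability measure. In
particular, this holds for Hecke--Maass cusp forms on the Siegel modular
variety $\Gamma\bs\Sp_{2n}(\R)/{\rm U}(n)$.}

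\medskip
\begin{pf}
By strong approximation the $\varphi_j$ lift to Hecke eigenfunctions on
$X$, with $S$ consisting of $2$ and the primes dividing the level. Cusp
forms are bounded, so the Theorem shows that the measures form a tight
family.
\end{pf}

\noindent
{\sc Remarks.}

\noindent (i) Only the number of available primes matters. Suppose that
$\varphi$ is an eigenfunction at the primes of a set that has at least
$x^a$ elements below $x$ for all large $x$, where $0<a\le1$. Replacing
$80n$ by $80n/a$ and $120n$ by $80n/a+40n$ in the Proposition, we obtain
the Theorem with exponent $a/(160n^2)$ and a constant depending on $n$
and the set.

\smallskip\noindent (ii) The Theorem makes no assumption at the
archimedean place, so it also applies to the microlocal lifts of
\cite{SV1}. It does not by itself give equidistribution. For that one
must still exclude, among other things, limits concentrated on orbits of
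subgroups such as $\Sp_{2a}\times\Sp_{2b}$. Lemmas 1--3 use the
structure of the symplectic group, and we do not know whether Lemma 4
has an analogue for every semisimple group.

\begin{thebibliography}{EMM}

\bibitem[A]{A} A.N. Andrianov, {\it Quadratic forms and Hecke
operators}, Springer, 1987.

\bibitem[BZ]{BZ} I.N. Bernstein, A.V. Zelevinsky, {\it Representations
of the group $GL(n,F)$ where $F$ is a non-archimedean local field},
Russian Math. Surveys {\bf 31} (1976).

\bibitem[B]{B} S. B\"ocherer, {\it Ein Rationalit\"atssatz f\"ur formale
Heckereihen zur Siegelschen Modulgruppe}, Abh. Math. Sem. Univ. Hamburg
{\bf 56} (1986).

\bibitem[EMM]{EMM} A. Eskin, G. Margulis, S. Mozes, {\it Upper bounds
and asymptotics in a quantitative version of the Oppenheim conjecture},
Ann. of Math. {\bf 147} (1998).

\bibitem[FS]{FS} A. de Faveri, Z. Shem-Tov, {\it Non-escape of mass for
arithmetic quantum limits on hyperbolic $4$-manifolds},
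arXiv:2405.04221.

\bibitem[GPR]{PSR} S. Gelbart, I. Piatetski-Shapiro, S. Rallis, {\it
Explicit constructions of automorphic $L$-functions}, Lecture Notes in
Math. {\bf 1254}, Springer, 1987.

\bibitem[G]{G} D. Grayson, {\it Reduction theory using semistability},
Comment. Math. Helv. {\bf 59} (1984).

\bibitem[GO]{GO} M. Gurevich, O. Offen, {\it A criterion for
integrability of matrix coefficients with respect to a symmetric space},
J. Funct. Anal. {\bf 270} (2016).

\bibitem[JLS]{JLS} J. J\"a\"asaari, S. Lester, A. Saha, {\it Mass
equidistribution for Saito--Kurokawa lifts}, Geom. Funct. Anal. {\bf 34}
(2024).

\bibitem[K]{K} Y. Kitaoka, {\it Arithmetic of quadratic forms},
Cambridge University Press, 1993.

\bibitem[L]{Li} E. Lindenstrauss, {\it Invariant measures and arithmetic
quantum unique ergodicity}, Ann. of Math. {\bf 163} (2006).

\bibitem[N]{N} S. Neshveyev, {\it Ergodicity of the action of the
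positive rationals on the group of finite adeles and the Bost--Connes
phase transition theorem}, Proc. Amer. Math. Soc. {\bf 130} (2002).

\bibitem[RS]{RS} Z. Rudnick, P. Sarnak, {\it The behaviour of
eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys.
{\bf 161} (1994).

\bibitem[SV1]{SV1} L. Silberman, A. Venkatesh, {\it On quantum unique
ergodicity for locally symmetric spaces}, Geom. Funct. Anal. {\bf 17}
(2007).

\bibitem[SV2]{SV2} L. Silberman, A. Venkatesh, {\it Entropy bounds and
quantum unique ergodicity for Hecke eigenfunctions on division
algebras}, arXiv:1606.02267.

\bibitem[S]{So} K. Soundararajan, {\it Quantum unique ergodicity for
$SL_2(\Z)\bs{\mathbb H}$}, Ann. of Math. {\bf 172} (2010).

\bibitem[T]{T} T. Tamagawa, {\it On the $\zeta$-functions of a division
algebra}, Ann. of Math. {\bf 77} (1963).

\bibitem[Z]{Z} A. Zaman, {\it Escape of mass on Hilbert modular
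varieties}, J. Number Theory {\bf 132} (2012).

\end{thebibliography}

\end{document}
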